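\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Inelastic particles on a line:\\ the quasi-elastic limit and blow-up of the density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $N$ point particles on a line, colliding with restitution coefficient $1-2\lambda/N$, we prove that the empirical measure converges to the solution of the McNamara--Young kinetic equation for as long as the spatial density of that solution is bounded. We also prove that for every $\lambda>0$ there are smooth, compactly supported data for which the density cannot stay bounded, although for $\lambda<1$ the particles never undergo inelastic collapse.
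\end{abstract}

\section{Introduction}
A granular gas consists of macroscopic grains that conserve momentum in collisions but lose kinetic energy. Kinetic equations for such gases are in wide use (see the survey \cite{Vi}), yet their link with the dynamics of the grains is poorly understood. One obstacle is \emph{inelastic collapse}: finitely many grains may collide infinitely many times in a finite time \cite{BM,MY1}. We study the simplest model in which this occurs.

Consider $N$ identical point particles on $\R$, which move freely between collisions. A collision reverses the relative velocity and multiplies it by $1-2\ve$, where $0<\ve<\frac12$. If the two particles exchange their labels at each collision, then they pass through each other and the collision law becomes
\begin{equation}\label{law}
v_i^+=v_i+\ve(v_j-v_i),\qquad v_j^+=v_j+\ve(v_i-v_j).
\end{equation}
The relabelling does not affect the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{(x_i(t),v_i(t))}$. In the \emph{quasi-elastic limit}, $N\to\infty$ with $N\ve=\lambda$ fixed, one expects $\mu^N$ to approach a solution of
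\begin{equation}\label{kin}
\partial_tf+v\,\partial_xf+\partial_v(Ff)=0,\qquad
F(t,x,v)=\lambda\int_\R|w-v|(w-v)f(t,x,w)\,dw .
\end{equation}
This equation was obtained formally by McNamara and Young \cite{MY2} and by Benedetto, Caglioti and Pulvirenti \cite{BCP}.

The paper \cite{BCP} constructs smooth solutions locally in time, and globally if $\lambda$ is small in terms of the data. Agueh \cite{Ag} constructed local weak solutions for bounded data. A global entropy bound was proved in \cite{ACI} for interactions that are weaker than (\ref{kin}) at small relative speeds. Carrillo, Shu, Wang and Xu \cite{CSWX} studied blow-up for equations of this type numerically and through a solution of infinite mass, leaving the case of finite mass open. For the particles, Benedetto and Caglioti \cite{BC} excluded collapse for $N\ve$ asymptotically below $\ln2$ and constructed it for $N\ve$ asymptotically above $\pi$.

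To our knowledge, the passage from (\ref{law}) to (\ref{kin}) has remained formal. The derivations of one-dimensional Boltzmann equations in \cite{CP,Re} concern stochastic dynamics. The theory of singular mean-field limits, from \cite{HJ} to the recent work \cite{DJ}, treats forces that are locally integrable functions of the position. Here the force is a Dirac mass in the position, and the dynamics need not even be globally defined.

\subsection{Main goal: the limit and its time of validity}
We derive (\ref{kin}) from the particle system for every $\lambda>0$, on every time interval on which the solution has bounded spatial density. No randomness or separation of the initial positions is required, and absence of collapse is a part of the conclusion. We then show that the restriction on the density is a real one: for every $\lambda>0$ some smooth solution of finite mass blows up. Along the way we raise the constant $\ln 2$ of \cite{BC} to $1$. We do not identify the limit after blow-up, nor the sharp constant for collapse.

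The key idea comes from Peszek's work \cite{Pe} on the Cucker--Smale model with a weakly singular weight. There, an inequality originating in \cite{KP},
\begin{equation}\label{kp0}
\int|\dot z|^2|z|^{-\theta}dt\le C\int|\ddot z|\,dt+\text{boundary terms},\qquad 0<\theta<1,
\end{equation}
is applied to $z=x_j-x_i$. It bounds the singular force by the total acceleration, which is then absorbed into the left-hand side. For (\ref{law}), the total force exerted by one particle on another is formally $\ve\int|\dot z|^2\delta_0(z)\,dt$, which is the left-hand side of an endpoint version of (\ref{kp0}). The absorption works whenever each particle meets at most $1/(2\ve)$ others. This controls any number of grazing recollisions without counting them.

We borrow some further ideas. The use of short time windows, with fast and slow partners treated separately, goes back to Hauray and Jabin \cite{HJ}. Stability around solutions of bounded density was proved for the one-dimensional Vlasov--Poisson system by Hauray \cite{Ha}. The functionals $Q$ and $Y$ below are variants of the interaction potentials of \cite{Bo,GP}; see also \cite{ACI}. Ordered sums of velocities, such as $G$ below, are familiar from consensus dynamics \cite{HT}.

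\section{Preliminaries and notation}
In Section \ref{stv} we bound the variation of the velocities, and in Section \ref{slim} we pass to the limit. Two lemmas used there are proved in Section \ref{slem}. Section \ref{sblow} treats blow-up. Throughout, $\ve=\lambda/N<\frac12$, and the positive constants $c,C$ may vary between occurrences. We put $H(z)=\frac12\sgn z$ and $H_a(z)=\max\{-\frac12,\min\{\frac12,\frac z{2a}\}\}$ for $a>0$.

\begin{defi}\label{dev}
A state consists of positions $x_i$, velocities $v_i$ and a linear order $\prec$ on the labels such that $i\prec j$ implies $x_i\le x_j$. A \emph{contact} is a pair of neighbours $i\prec j$ with $x_i=x_j$ and $v_i>v_j$. An \emph{evolution} starts from distinct positions and proceeds as follows. If there is no contact, the particles move freely until one appears. Otherwise one contact is chosen and a \emph{collision} is performed: (\ref{law}) is applied, and $i$ and $j$ are exchanged in the order. \emph{Collapse} means that infinitely many collisions occur in a bounded time interval.
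\end{defi}

\begin{rem}
A multiple collision is thus resolved into binary ones, and the choice of their order is arbitrary. The state at time $t$ is the one after all collisions at that time. When we say that a bound holds \emph{at all stages}, we include the states between simultaneous collisions. By (\ref{law}), the velocities stay in the convex hull of the initial ones.
\end{rem}

Let $w_{ij}=v_j-v_i$. Let $\sigma_{ij}=\frac12$ if $i\prec j$, $\sigma_{ij}=-\frac12$ if $j\prec i$, and $\sigma_{ii}=0$. We write $\Delta$ for a jump at a collision and use the superscripts $-,+$ for values just before and after it. At a collision of $i$ and $j$,
\begin{equation}\label{jump}
\Delta\sigma_{ij}=\sgn w_{ij}^-,\qquad \Delta v_i=\ve|w_{ij}^-|\,\Delta\sigma_{ij}.
\end{equation}
For a time interval $J=(s,t]$ we define
\[
S_{ij}(J)=\sum_{\text{collisions of }i,j\text{ in }J}|w_{ij}^-|,\qquad A_i(J)=\ve\sum_jS_{ij}(J).
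\]
Thus $A_i(J)$ is the sum of the absolute values of all jumps of $v_i$ in $J$.

\begin{defi}\label{dsol}
A \emph{solution of bounded density} on $[0,T]$ is a weakly continuous family $(f_t)$ of probability measures on $\R^2$ with the following properties. For some $U,\bar\rho>0$ and all $t$, the measure $f_t$ is supported in $\R\times[-U,U]$ and its $x$-marginal has a density $\rho(t,\cdot)\le\bar\rho$. Moreover (\ref{kin}) holds in distributions, where we write $f_t=\rho(t,x)\,dx\,\nu_{t,x}(dv)$ and
$F=\lambda\rho(t,x)\int|w-v|(w-v)\,\nu_{t,x}(dw)$.
\end{defi}

Every bounded weak solution with bounded velocity support, in particular the local solutions of \cite{BCP,Ag}, is of this kind. Since $|F|\le4\lambda U^2\bar\rho$ for $|v|\le U$, the superposition principle \cite[Theorem 8.2.1]{AGS} gives the following.

\begin{prop}\label{sup}
For a solution of bounded density there is a probability measure $P$ on absolutely continuous curves $\gamma=(X,V):[0,T]\to\R^2$ such that $\gamma(t)$ has law $f_t$ for every $t$, and $P$-almost every curve satisfies $\dot X=V$, $\dot V=F(t,X,V)$ for a.e.\ $t$.
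\end{prop}

We use the Prokhorov distance $d$, which metrizes weak convergence. By Strassen's theorem \cite[Section 11.6]{Du}, $d(\mu,\nu)$ is the infimum of those $\eta$ for which some coupling of $\mu$ and $\nu$ gives mass at most $\eta$ to the set $\{\max(|x-x'|,|v-v'|)>\eta\}$.

\section{Main result}
The first theorem is the derivation of the kinetic equation.

\begin{theo}\label{main}
Let $\lambda>0$ and let $f$ be a solution of bounded density on $[0,T]$. There is $C=C(\lambda,U,\bar\rho,T)$ with the following property. If $N>2\lambda$, $|v_i(0)|\le U$ for all $i$, and $d(\mu_0^N,f_0)\le1/C$, then every evolution has finitely many collisions in $[0,T]$, and
\[
\sup_{0\le t\le T}d(\mu^N_t,f_t)\le C\,d(\mu_0^N,f_0).
\]
\end{theo}

\begin{coro}\label{cor}
\begin{enumerate}
\item A solution of bounded density is determined by its initial datum.
\item Let $f_0$ have compact support and let the initial points be independent with law $f_0$. For $\kappa\in(0,1)$ and large $N$, with probability at least $1-\kappa$ there is no collapse in $[0,T]$ and $\sup_td(\mu_t^N,f_t)\le C\kappa^{-1}N^{-1/4}$.
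\end{enumerate}
\end{coro}

The other two theorems show that the kinetic equation blows up even in a regime where the particles cannot collapse.

\begin{theo}\label{blow}
For every $\lambda>0$ there are a probability density $f_0\in C_c^\infty(\R^2)$ and $T>0$ such that no solution of bounded density on $[0,T]$ starts from $f_0$. In particular there is no bounded solution on $[0,T]$ with bounded velocity support.
\end{theo}

\begin{theo}\label{nocol}
If $N\ve<1$, then every evolution has finitely many collisions in $[0,\infty)$.
\end{theo}

\subsection{Variation of the velocity}\label{stv}
The estimate of this section depends only on the local number of particles.

\begin{prop}\label{tv}
Let $|v_i|\le1$ for all $i$ and let $h>0$. Suppose that there are finitely many collisions up to time $s$, and that at time $s$ every closed interval of length $4h$ contains at most $n$ particles, where $n\ve\le\frac12$. Then there are finitely many collisions in $J=(s,s+h]$, and $A_i(J)\le4n\ve$ for all $i$.
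\end{prop}

We need the inequality from the Appendix and the following lemma, which also contains Theorem \ref{nocol}. The \emph{rank} of a particle is its place in the order $\prec$.

\begin{lem}\label{block}
If an evolution has infinitely many collisions, then there is a block of $n'\ge1/\ve$ consecutive ranks in which every two neighbouring ranks collide infinitely often.
\end{lem}

\begin{proof}[Proof of Proposition \ref{tv}]
Suppose that collisions accumulate at a time $t^*\le s+h$, and take the block from Lemma \ref{block}. The position of the particle of a given rank is a $1$-Lipschitz function of time, and these positions have a common limit at $t^*$ for all ranks in the block. At time $s$ they therefore lie in an interval of length $2h$. This gives $n'\le n\le1/(2\ve)$, a contradiction.

Let $A=\max_iA_i(J)<\infty$. The particles that meet $i$ during $J$ lie within $2h$ of $x_i$ at time $s$, so there are at most $n$ of them. By (\ref{kp1}), $S_{ij}(J)\le2+A$. Hence $A\le n\ve(2+A)\le2n\ve+\frac12A$.
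\end{proof}

\subsection{Passage to the limit}\label{slim}
The change of variables $(t,x,v)\mapsto(\bar\rho Ut,\bar\rho x,v/U)$ preserves both dynamics and changes $d$ by bounded factors. So we assume $U=\bar\rho=1$. Then $|\dot V|\le4\lambda$ along the curves of Proposition \ref{sup}.

We first write the kinetic force in a form that contains no Dirac mass. For $b\ge0$ let $G_b(w)=(|w|-b)_+$. For two curves $\gamma,\gamma'$, with $z=X'-X$, and for $s<t$, put
\[
I_b(\gamma,\gamma')=\Big[G_b(\dot z)H(z)\Big]_s^t-\int_s^tH(z)\,\frac{d}{dt'}G_b(\dot z)\,dt'.
\]

\begin{lem}\label{weak}
For $P$-almost every $\gamma$, all $s<t$ and all $b\ge0$,
\[
\Big|V(t)-V(s)-\lambda\int I_b(\gamma,\gamma')\,dP(\gamma')\Big|\le2\lambda b\,(t-s).
\]
\end{lem}

We discard the exceptional curves. Let $\Pi$ be a probability measure on pairs $(i,\gamma)$ whose marginals are the uniform measure on $\{1,\dots,N\}$ and $P$. The \emph{error} of $(i,\gamma)$ at time $t$ is $\max\{|x_i(t)-X(t)|,|v_i(t)-V(t)|\}$.

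\begin{prop}\label{short}
There are $\tau,\eta_0>0$ and $M\ge1$, depending only on $\lambda$, such that the following holds. Suppose that there are finitely many collisions up to time $s$. Let $0<\eta\le\eta_0$, and let $\cG$ be a set with $\Pi(\cG)\ge1-\eta$ on which the error at time $s$ is at most $\eta$. Then on $[s,\min\{s+\tau,T\}]$ there are finitely many collisions and the error on $\cG$ is at most $M\eta$.
\end{prop}

\begin{proof}
Put $h=M\eta$, and assume $\tau,h\le1$ and $7\lambda h\le\frac12$. Divide the time interval into at most $\tau/h+1$ windows $(t_k,t_{k+1}]$ of length at most $h$, with $t_0=s$. We argue by induction. Assume that up to $t_k$ there are finitely many collisions and the error on $\cG$ is at most $h$. The constants below depend only on $\lambda$.

\medskip\noindent\textbf{Step 1.} \emph{Rough bounds.}
At each of the times $t_0,\dots,t_k$, the fraction of particles in a closed interval of length $4h$ is at most $\eta+6h\le7h$. By Proposition \ref{tv}, each window $J$ up to $t_{k+1}$ has finitely many collisions, and
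\begin{equation}\label{rough}
A_i(J)\le28\lambda h\qquad\text{for every particle }i.
\end{equation}
Let $B=1+32\lambda$. On $\cG$, at all stages up to $t_{k+1}$, it follows that
\begin{equation}\label{rough2}
|v_i-V|\le Bh,\qquad|x_i-X|\le\xi:=\eta+Bh\tau.
\end{equation}
Summing (\ref{rough}) over the windows and using (\ref{kp1}), we also get $S_{ij}((s,t_{k+1}])\le C$ for all $i,j$.

Fix $(i,\gamma)\in\cG$ and $t\le t_{k+1}$. By (\ref{jump}),
\begin{equation}\label{vi}
v_i(t)-v_i(s)=\lambda\int\Big(\sum|w_{ij}^-|\,\Delta\sigma_{ij}\Big)\,d\Pi(j,\gamma'),
\end{equation}
where the sum runs over the collisions of $i$ and $j$ in $(s,t]$. We compare this with Lemma \ref{weak} for $b=2Bh$. Both the sum and $I_b$ are bounded by $C$, so the complement of $\cG$ contributes at most $C\eta$ to either integral. From now on $(j,\gamma')\in\cG$ and $z=X'-X$.

\medskip\noindent\textbf{Step 2.} \emph{Replacing the collision speeds.}
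By (\ref{rough2}) we have $|w_{ij}-\dot z|\le b$. Hence at each collision
\[
0\le|w_{ij}^-|-G_b(\dot z)\le\min\{|w_{ij}^-|,2b\}.
\]
We claim that these differences add up to at most $2b$ in any one window $J$. If $|w_{ij}|>56\lambda h$ at the start of $J$, then $w_{ij}$ keeps its sign by (\ref{rough}). Since $\sigma_{ij}$ takes only two values, (\ref{jump}) then allows at most one collision. In the opposite case (\ref{kp2}) gives $S_{ij}(J)\le112\lambda h\le2b$. This proves the claim.

In one window, $i$ meets at most a fraction $7h$ of the particles. So replacing $|w_{ij}^-|$ by $G_b(\dot z)$ in (\ref{vi}) costs at most
\[
\lambda\cdot7h\cdot2b\cdot(\tau/h+1)\le C(h\tau+h^2).
\]

\medskip\noindent\textbf{Step 3.} \emph{Replacing the order.}
The function $G_b(\dot z)$ is bounded by $2$ and is $8\lambda$-Lipschitz in time. Integration by parts gives
\[
\sum G_b(\dot z)\,\Delta\sigma_{ij}=\Big[G_b(\dot z)\sigma_{ij}\Big]_s^t-\int_s^t\sigma_{ij}\,\frac{d}{dt'}G_b(\dot z)\,dt'.
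\]
By (\ref{rough2}), $\sigma_{ij}=H(z)$ unless $|z|\le2\xi$. At each time the curves $\gamma'$ with $|z|\le2\xi$ have measure at most $4\xi$. So, after integration over $\cG$, the right-hand side differs from $I_b$ by at most $C\xi$.

\medskip\noindent\textbf{Step 4.} \emph{Closing the induction.}
By Steps 1--3 and Lemma \ref{weak}, the error of $(i,\gamma)$ at time $t$ is at most $C_1(\eta+h\tau+h^2)$, where $C_1\ge1$ depends only on $\lambda$. Take $M=3C_1$ and $\tau=1/(3C_1)$. Choose $\eta_0$ so that $M\eta_0\le\min\{1/(3C_1),1/(14\lambda)\}$. Then the error is at most $h$ up to $t_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta>d(\mu_0^N,f_0)$, and choose a coupling as in the definition of $d$. Disintegrating $P$ with respect to $\gamma(0)$, we lift it to a measure $\Pi$ as above. Let $\cG$ be the set where the initial error is at most $\eta$. Put $k=\lceil T/\tau\rceil$. If $M^k\eta\le\eta_0$, we can apply Proposition \ref{short} $k$ times with the same $\Pi$ and $\cG$. This excludes collapse and gives $d(\mu_t^N,f_t)\le M^k\eta$ on $[0,T]$. Now let $\eta$ decrease to $d(\mu_0^N,f_0)$.
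\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Two solutions with the same datum are limits of the same sequence of evolutions, which proves the first point. For the second, cover the support of $f_0$ by $O(a^{-2})$ disjoint squares $\square$ of side $a$. Then $d(\mu_0^N,f_0)\le a+\sum_\square|\mu_0^N(\square)-f_0(\square)|$. By the Cauchy--Schwarz inequality the sum has expectation at most $C/(a\sqrt N)$. Take $a=N^{-1/4}$ and use Markov's inequality and Theorem \ref{main}.
\end{proof}

\subsection{Proofs of Lemmas \ref{block} and \ref{weak}}\label{slem}
\begin{proof}[Proof of Lemma \ref{block}]
Take a maximal block of $n'\ge2$ consecutive ranks in which every two neighbours collide infinitely often. After finitely many collisions, which we discard, the block does not collide with the other particles. Let $u_1,\dots,u_{n'}$ be its velocities listed by rank, and put
\[
Q=\sum_{k<l}(u_k-u_l),\qquad G=\sum_{k<l}|u_k-u_l|.
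\]
A collision with speed $w=u_k-u_{k+1}>0$ lowers $u_k$ and raises $u_{k+1}$ by $(1-\ve)w$. So it lowers $Q$ by $2(1-\ve)w$. Since $Q$ is bounded, $\sum w<\infty$ and each $u_k$ converges. Neighbours collide infinitely often with speeds tending to zero, so the limits are equal. Thus $Q\to0$ and $G\to0$.

The quantity $G$ does not depend on the order, and by (\ref{law}) a collision lowers it by at most $2(n'-1)\ve w$. The initial values therefore satisfy
\[
0<G_0\le2(n'-1)\ve\sum w=\frac{(n'-1)\ve}{1-\ve}\,Q_0\le\frac{(n'-1)\ve}{1-\ve}\,G_0 .
\]
Hence $n'\ve\ge1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weak}]
Let $I_b^a$ be defined like $I_b$, with $H_a$ in place of $H$. Integrating by parts,
\[
I_b^a=\frac1{2a}\int_s^tG_b(\dot z)\,\dot z\,\mathbf 1_{\{|z|<a\}}\,dt'.
\]
Let $F_a(t,x,v)$ be the mean of $F(t,\cdot,v)$ over $(x-a,x+a)$. We have $|G_b(w)w-|w|w|\le2b$ for $|w|\le2$, and $P(|z|<a)\le2a$ at each time. Hence
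\[
\Big|\lambda\int I_b^a\,dP(\gamma')-\int_s^tF_a(t',X,V)\,dt'\Big|\le2\lambda b\,(t-s).
\]
The function $F$ is uniformly Lipschitz in $v\in[-1,1]$. Lebesgue's differentiation theorem, applied for rational $v$, shows that $F_a\to F$ as $a\to0$ for all such $v$ and all $(t,x)$ outside one null set. Since $\rho\le1$, almost every curve spends zero time in that set. Dominated convergence finishes the proof.
\end{proof}

\subsection{Blow-up of the density}\label{sblow}
We send a fast stream through a narrow bunch of particles. The stream slows down on its way, so it pushes the rear of the bunch harder than the front. This confines the bunch in the manner of one-dimensional gravity. Collisions inside the bunch remove energy, and its oscillations die out in finite time, like those of a bouncing ball. We follow this process in the particle system and transfer the conclusion by Theorem \ref{main}.

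\begin{proof}[Proof of Theorem \ref{blow}]
Fix an integer $q\ge2$ with $m:=\lambda/q\le\frac14$, and put $\ell=\lambda/4$. In this proof $c$, $C$ and the constants in $O(\cdot)$ depend only on $m$. We shall choose first $\delta\le\frac1{16}$, depending on $m$, then $T=\min\{\delta/80,\ell/8\}$, and then $r<T/100$.

\medskip\noindent\textbf{Step 1.} \emph{The data.}
Let
\[
\lambda f_0(x,v)=m\,\psi(x,v)+\chi(x)\varphi(v).
\]
Here $\psi$ and $\varphi$ are smooth probability densities supported in $[-r,r]^2$ and $[1-\delta,1+\delta]$. The function $\chi\in C_c^\infty((-\infty,-r))$ satisfies $0\le\chi\le1$, $\chi=1$ on $[-\ell,-2r]$, and $\int\chi=\lambda-m$. Suppose that a solution $f$ of bounded density exists on $[0,T]$.

Let $N$ be a multiple of $q$. The \emph{weight} of a set of particles is $\ve$ times their number. The \emph{bunch} $\cB$ consists of $n=N/q$ particles in $[-r,r]^2$, with distinct positions, whose empirical measure converges to $\psi$. Its weight is $m$. The other particles form the \emph{stream}. The $k$-th of them starts at the point where the primitive of $\chi$ equals $(k-\frac12)\ve$. Their velocities run cyclically through $\lfloor\sqrt N\rfloor$ equidistributed quantiles of $\varphi$. In $[-\ell,-2r]$ the stream is thus periodic, with period $p=\ve\lfloor\sqrt N\rfloor\to0$ and weight $p$ per period. We always resolve the leftmost contact first.

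We have $\mu_0^N\to f_0$ weakly. By Theorem \ref{main}, for large $N$ there is no collapse in $[0,T]$, and $\eta_N:=\sup_td(\mu^N_t,f_t)\to0$. Fix an arbitrary $\varrho>0$. Below, $N$ is large depending on all the parameters, including $\varrho$.

\medskip\noindent\textbf{Step 2.} \emph{The stream.}
All relative speeds are at most $2$. Let $r\le t\le T$. The stream particles that a given particle can meet up to time $t$ have weight at most $5t$. Since $m+5T\le\frac12$, inequality (\ref{kp1}) on $(0,t]$ gives $\max A_i\le\frac12(2+\max A_i)$. Hence $A_i\le2$ and $S_{ij}\le4$, and collisions with the stream contribute at most $20t$ to each $A_i$. For $A=\max_{i\in\cB}A_i$, inequality (\ref{kp2}) now gives $A\le m(2r+2A)+20t$. So at all stages up to time $t$,
\begin{equation}\label{slow}
|v_i|\le2r+40t\le\delta\qquad(i\in\cB).
\end{equation}

For any particle $i$, let $\nu_i$ be the number of bunch particles preceding it, and let $g_i=(1-\ve)^{\nu_i}\in[\frac34,1]$. If a stream particle $k$ is faster than the bunch, a collision with $i\in\cB$ raises $\nu_k$ by one and replaces $v_k$ by $(1-\ve)v_k+\ve v_i$. By induction over the collisions,
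\[
|v_k-g_k|\le\delta+m\delta+20T\le2\delta,\qquad v_k\ge\tfrac12 .
\]
We call a collision of $i\in\cB$ with the stream a \emph{kick}. It changes $v_i$ by $\ve(g_i+O(\delta))$.

Let $x_*(t)=\min_{i\in\cB}x_i(t)$ and
\[
\Omega=\big\{(t,x):\ 0\le t\le T,\ -\ell+2t<x<\min\{x_*(t),\,-2r+t/2\}\big\}.
\]
Let $\Omega'$ consist of the points of $\Omega$ whose translate by $p$ to the right is also in $\Omega$. No particle enters $\Omega'$ or $\Omega'+p$. Indeed, the left boundaries outrun all particles, the right boundaries have speed at most $\frac12$, and the bunch lies to the right. Collisions are local and are resolved by a translation invariant rule. The motion in each of these two regions is therefore determined by the particles initially in it, and so the configuration in $\Omega$ is $p$-periodic at all times. The weight of $[-\ell/2,-\ell/2+p)$ stays equal to $p$, because a particle leaves this interval exactly when its translate enters. Thus every spatial interval in $\Omega$ carries a weight equal to its length, up to $O(p)$.

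Let $\Phi(t)$ be the weight of the stream particles that have passed the first bunch particle. Before passing it, they approach $x_*$ with speed between $1-3\delta$ and $1+3\delta$. For $t\ge8r$ the right boundary of $\Omega$ is $x_*$. Hence
\begin{equation}\label{flux}
\Phi(t)-\Phi(s)=(1+O(\delta))(t-s)+O(p),\qquad 8r\le s\le t\le T.
\end{equation}
Let $D(t)\le2r+2\delta t$ be the spatial diameter of the bunch. A stream particle inside the bunch at a time $t\ge40r$ passed $x_*$ no earlier than $t-4D(t)>8r$. By (\ref{flux}),
\begin{equation}\label{inside}
\text{the weight of the stream inside the bunch is at most }C(D(t)+p).
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{One cycle.}
From now on, indices belong to $\cB$, and $\la\cdot\ra$ denotes the average over all free indices. Put $\hat x_i=x_i-\la x\ra$, $\hat v_i=v_i-\la v\ra$ and $\bar g=\la g\ra$. The numbers $g_i$ are only permuted by the dynamics. Along the order they decrease from $1$ to $g_*=(1-\ve)^{n-1}$, in steps between $\frac34\ve$ and $\ve$. Hence $a_-=1-\bar g$ and $a_+=\bar g-g_*$ lie in $[m/4,m]$. Moreover, for any numbers $z_i$,
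\begin{equation}\label{tri}
\la|g_i-g_j||z_i-z_j|\ra\ge c\,\la|z_i-z_j|\ra .
\end{equation}
To see this, note that for given $i,j$ at least $n/3$ indices $k$ have $|\nu_k-\nu_i|\ge n/8$ and $|\nu_k-\nu_j|\ge n/8$. Average $|z_i-z_j|\le|z_i-z_k|+|z_k-z_j|$ over those $k$.

Let $\phi(x)=a_+x$ for $x\ge0$ and $\phi(x)=-a_-x$ for $x\le0$. Define
\begin{gather*}
R=\max_i\big(\tfrac12\hat v_i^2+\phi(\hat x_i)\big),\qquad K=\tfrac12\la\hat v^2\ra,\qquad Y=\la\sigma_{ij}|w_{ij}|w_{ij}\ra,\\
W=-\la(g-\bar g)x\ra=\tfrac12\la|g_i-g_j||x_i-x_j|\ra,\qquad E=K+W+\tfrac m6Y .
\end{gather*}
Since $|Y|\le2K$, inequality (\ref{tri}) gives
\begin{equation}\label{equiv}
c\,\la\hat v^2+|\hat x|\ra\le E\le C(K+W)\le CR .
\end{equation}
Let $L=1+20/m$. We claim that there are $C_0\ge1$ and $c_0,\beta\in(0,1)$, depending only on $m$, such that the following holds for small $\delta$. If $t_0\ge40r$, $\varrho\le R(t_0)\le\delta^2$ and $t_1:=t_0+L\sqrt{R(t_0)}\le T$, then
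\begin{align}
R(t_1)&\le C_0R(t_0),\label{c1}\\
E(t_1)&\le(1-c_0)E(t_0)+C_0\delta R(t_0),\label{c2}\\
R(t_1)&\le(1-c_0)R(t_0)\qquad\text{if }E(t_0)\le\beta R(t_0).\label{c3}
\end{align}

Write $R_0=R(t_0)$. On $[t_0,t_1]$, (\ref{slow}) gives $D\le CR_0+2\delta L\sqrt{R_0}\le C\delta\sqrt{R_0}$. Let
\[
Z_i=R_0^{-1/2}\big(\text{weight of the stream particles following }i\text{ in the order}-\Phi(t_0)\big).
\]
Pass to the Galilean frame of the centre of mass of the bunch at $t_0$. Measure time from $t_0$, and use the units $R_0$ for length and $\sqrt{R_0}$ for time and velocity. Both $R$ and $E$ are divided by $R_0$. So now $t\in[0,L]$ and $R(0)=1$.

Collisions inside the bunch still obey (\ref{law}). The function $Z_i$ changes only at kicks, and (\ref{flux}) and (\ref{inside}) give
\begin{equation}\label{kick}
\Delta v_i=(g_i+O(\delta))\Delta Z_i\ \text{ at a kick},\qquad0<\Delta Z_i\le\delta,\qquad|Z_i-t|\le C\delta\ \text{ at all stages}.
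\end{equation}
For $A=\max A_i((0,L])$, inequality (\ref{kp2}) gives $A\le m(C+2A)+C$. Hence
\begin{equation}\label{crude}
A_i+S_{ij}+|x_i|+|v_i|\le C\qquad\text{on }[0,L].
\end{equation}
This proves (\ref{c1}).

We shall need to replace $dZ_i$ by $dt$. Let $\Theta_i$ be functions whose supremum and variation are at most $C$, and suppose that $|\Theta_i-\Theta_j|\le C|w_{ij}|$ just before each collision of $i$ and $j$. Then
\begin{equation}\label{repl}
\Big\la\int_s^t\Theta_i^-g_i\,dZ_i\Big\ra=\int_s^t\la\Theta g\ra\,dt'+O(\delta).
\end{equation}
Indeed, apply the product rule to $\la\Theta_ig_i(Z_i-t)\ra$. The boundary terms and the variation of $\Theta_i$ contribute $O(\delta)$ by (\ref{kick}). The numbers $g_i$ change only at collisions inside the bunch. At a collision of $i$ and $j$ we have $Z_i=Z_j$ and $\Delta g_i=-\Delta g_j$, with $|\Delta g_i|\le\ve$. Its contribution is therefore at most $C\delta\ve|w_{ij}^-|/n$. These contributions add up to $O(\delta)$ by (\ref{crude}).

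\medskip\noindent\textbf{Step 4.} \emph{Proof of (\ref{c2}).}
Consider a collision of $i$ and $j$ with speed $w$. It preserves $W$ and lowers $K$ by $\ve(1-\ve)w^2/n\ge mw^2/(2n^2)$. The pair itself changes $Y$ by at most $2w^2/n^2$. For a third index $k$ we have $\sigma_{ik}=\sigma_{jk}$, and $|w_{ik}|w_{ik}+|w_{jk}|w_{jk}$ changes by at most $2\ve w^2$, since the derivative of $u\mapsto|u|u$ is $2$-Lipschitz. So $|\Delta Y|\le(2+2m)w^2/n^2\le3w^2/n^2$, and $E$ does not increase.

During free motion $\dot E=\dot W=-\la g\hat v\ra$. A kick on $i$ changes $E$ by $n^{-1}(\Theta_i^-g_i+O(\delta))\Delta Z_i$, where
\[
\Theta_i=\hat v_i-\frac{2m}{3n}\sum_j\sigma_{ij}|w_{ij}|.
\]
These functions satisfy the assumptions of (\ref{repl}), because the variation of $\sigma_{ij}|w_{ij}|$ is at most $S_{ij}+A_i+A_j$. Since $\sigma_{ij}(g_i-g_j)=\frac12|g_i-g_j|$, we have
\[
\la\Theta g\ra=\la g\hat v\ra-\tfrac m6\la|g_i-g_j||w_{ij}|\ra .
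\]
By (\ref{tri}) and (\ref{repl}),
\begin{equation}\label{decay}
E(t)+c\int_s^t\la|\hat v|\ra\,dt'\le E(s)+C\delta,\qquad0\le s\le t\le L.
\end{equation}

Collisions inside the bunch preserve $\la\hat x\hat v\ra$. So (\ref{repl}) with $\Theta_i=\hat x_i$ gives
\[
\Big[\la\hat x\hat v\ra\Big]_s^t=\int_s^t(2K-W)\,dt'+O(\delta).
\]
By (\ref{crude}), both $K$ and $|\la\hat x\hat v\ra|$ are at most $C\la|\hat v|\ra$. Averaging over $s\in[0,L/3]$ and $t\in[2L/3,L]$, we obtain
\[
\int_{L/3}^{2L/3}E\,dt\le C\int_0^L\la|\hat v|\ra\,dt+C\delta .
\]
Using (\ref{decay}) on both sides, we get $E(L)\le C(E(0)-E(L))+C\delta$. This is (\ref{c2}).

\medskip\noindent\textbf{Step 5.} \emph{Proof of (\ref{c3}).}
Let $\theta>0$ be small, depending on $m$. Put $\beta=\theta^5$, and assume $\delta\le\theta^5$ and $E(0)\le\beta$. Set $y_i=x_i-\bar gt^2/2$ and $u_i=v_i-\bar gt$. By (\ref{repl}) with $\Theta=1$, these differ from $\hat x_i$ and $\hat v_i$ by $O(\delta)$.

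We first find a core that stays nearly at rest. Divide $[0,L]$ into $\lceil L/\theta\rceil$ equal windows. Let $\cC$ be the set of those $j$ with $|\hat x_j|,|\hat v_j|\le\theta$ at the endpoints of all the windows. By (\ref{decay}), $E\le C\theta^5$. So by (\ref{equiv}) and Chebyshev's inequality, $\cC$ has at least $(1-\theta)n$ elements. On a window $J$, let $A=\max_{j\in\cC}A_j(J)$. We use (\ref{kp2}) for partners in $\cC$, (\ref{crude}) for the rest of the bunch, and (\ref{kick}) for the kicks. This gives $A\le m(2\theta+2A)+C\theta$. Hence, for some $b=C\theta\ge\theta$,
\[
|y_j|,|u_j|\le b\qquad\text{at all stages, for }j\in\cC.
\]

Fix any $i\in\cB$, write $y=y_i$ and $u=u_i$, and let $e=\frac12u^2+\phi(y)$. Then $e(0)\le1$. There are three contributions to the change of $e$.

(a) Collisions with $\cB\setminus\cC$ change $u$, and hence $e$, by at most $C\theta$ in total, by (\ref{crude}).

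(b) A collision with $j\in\cC$ at speed $w$ changes $e$ by at most $-\frac12\ve w^2+\ve bw$. The terms $\ve bw$ add up to at most $C\theta$.

(c) Kicks and free motion contribute $(u^-g_i+O(\delta))\,dZ_i-u\,\omega_0(y)\,dt$, where $\omega_0=\bar g-\phi'$ equals $1$ for $y<0$ and $g_*$ for $y>0$. Let $\omega$ agree with $\omega_0$ for $|y|\ge b$ and be affine on $[-b,b]$. Let $\zeta(y)=(2-|y|/b)_+$. If $|y|>b$, the whole core lies on one side of $i$. Hence $|g_i-\omega(y)|\le\theta+\zeta(y)$ at all stages, and
\[
ug_i\le u\,\omega(y)+|u|\zeta(y)+C\theta .
\]
The right-hand side is bounded and has variation at most $C/b$. By (\ref{kick}), integrating it against $dt$ instead of $dZ_i$ costs at most $C\delta/b$. So on any subinterval the contribution (c) is at most
\[
C\theta+C\int_0^L|u|\,\mathbf 1_{\{|y|<2b\}}\,dt\le C\sqrt\theta .
\]
The last step uses the Cauchy--Schwarz inequality and (\ref{kp3}) with $z=y$.

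Therefore, from any stage to any later one, $e$ increases by at most
\begin{equation}\label{loss}
C\sqrt\theta-\frac\ve2\sum w^2,
\end{equation}
where the sum runs over the intervening collisions of $i$ with the core. If $e\le\frac12$ at some stage, then $e(L)\le\frac12+C\sqrt\theta$.

Suppose instead that $e>\frac12$ at all stages. By (\ref{loss}) we have $|u|\le2$. In the strip $|y|\le2b$ we have $|u|\ge\frac12$, and $u$ cannot change sign there because its individual jumps are smaller than $1$. So every visit to the strip lasts at most $8b$, and every visit that begins and ends inside $(0,L)$ crosses it. While $y>2b$, the particle does not meet the core and $g_i\le g_*+\theta$. By (a) and (\ref{kick}), on such a time interval
\[
u(t)-u(s)\le-a_+(t-s)+C\theta .
\]
The interval therefore has length at most $5/a_+\le20/m$. The same bound holds for $y<-2b$. Since $L>20/m+16b$, the particle crosses the strip. In doing so it collides with every core particle at a speed of at least $\frac14$. By (\ref{loss}), $e(L)\le1+C\sqrt\theta-m/64$.

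In both cases, for small $\theta$, we obtain $R(L)\le1-m/100$. This proves (\ref{c3}).

\medskip\noindent\textbf{Step 6.} \emph{Conclusion.}
We return to the original units. By (\ref{c1}) and (\ref{c3}), in every cycle
\[
R(t_1)\le(1-c_0)R(t_0)+\frac{C_0}\beta E(t_0).
\]
Put $\Lambda=R+\frac{2C_0}{\beta c_0}E$, so that $R\le\Lambda\le CR$. Fix $\delta$ so small that, in addition to the earlier requirements, $4C_0^2\delta\le\beta c_0^2$. Then (\ref{c2}) gives $\Lambda(t_1)\le(1-c_0/2)\Lambda(t_0)$.

By (\ref{slow}), $R(40r)\le Cr$. Starting at time $40r$, we repeat the cycle for as long as $R\ge\varrho$. After $k$ cycles $R\le Cr(1-c_0/2)^k$, and the elapsed time is at most $40r+C\sqrt r$. Choose $r$ so small that $Cr\le\delta^2$ and $40r+C\sqrt r\le T$. This choice does not depend on $f$, $\varrho$ or $N$, and it keeps the assumptions of Step 3 in force.

Thus at some time in $[0,T]$ we have $R<\varrho$. At that time a fraction $1/q$ of the particles lies in an interval of length $C\varrho$. By the definition of $d$,
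\[
\frac1q\le\eta_N+\bar\rho\,(C\varrho+2\eta_N).
\]
Letting $N\to\infty$ and then $\varrho\to0$, we reach a contradiction.
\end{proof}

\section{Appendix}
Here we prove the endpoint forms of (\ref{kp0}). The argument is the integration by parts of \cite{KP,Pe}, with the primitive of $|z|^{-\theta}$ replaced by $H_a$ or by the order variable $\sigma_{ij}$.

\begin{lem}
If there are finitely many collisions in $J=(s,t]$, then
\begin{align}
S_{ij}(J)&\le\tfrac12\big(|w_{ij}(s)|+|w_{ij}(t)|\big)+\tfrac12\big(A_i(J)+A_j(J)\big)\label{kp1}\\
&\le|w_{ij}(s)|+A_i(J)+A_j(J).\label{kp2}
\end{align}
If $z$ is Lipschitz on $[s,t]$ and $\dot z$ has bounded variation, then for every $a>0$
\begin{equation}\label{kp3}
\frac1{2a}\int_s^t|\dot z|^2\,\mathbf 1_{\{|z|<a\}}\,dt'\le\sup|\dot z|+\tfrac12\operatorname{Var}\dot z .
\end{equation}
\end{lem}

\begin{proof}
At each collision of the system,
\[
\Delta(\sigma_{ij}w_{ij})=w_{ij}^-\Delta\sigma_{ij}+\sigma_{ij}^+\Delta w_{ij}.
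\]
By (\ref{jump}), the first term on the right equals $|w_{ij}^-|$ if $i$ collides with $j$, and vanishes otherwise. Summing over $J$ and using $|\sigma_{ij}|\le\frac12$ gives (\ref{kp1}). Then (\ref{kp2}) follows from $|w_{ij}(t)|\le|w_{ij}(s)|+A_i(J)+A_j(J)$. The left-hand side of (\ref{kp3}) equals
\[
\int_s^t\dot z\,dH_a(z)=\big[\dot z\,H_a(z)\big]_s^t-\int_s^tH_a(z)\,d\dot z,
\]
and $|H_a|\le\frac12$.
\end{proof}

\end{document}
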